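\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fl}{\mathscr{F}}
\newcommand{\CR}{\mathrm{cr}}
\newcommand{\dG}{\partial\Gamma}
\newcommand{\ddG}{\partial^{(2)}\Gamma}

\begin{document}

\title{Hitchin representations and the Toda equations for geodesic currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least $2$ and let $G$ be a split real simple group of adjoint type. A Hitchin representation of $\pi_1(S)$ into $G$ has one geodesic current for each simple root. We determine which tuples of currents arise in this way: they are exactly the solutions of a measure-theoretic form of the Toda equations for the Cartan matrix of $G$. This gives an entropy rigidity theorem that characterizes the length spectra of Hitchin representations. We also use the equations to prove a systolic inequality for the simple root lengths, which in general are not intersection numbers with any current.
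\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed connected oriented surface of genus at least $2$, let $\Gamma=\pi_1(S)$, and let $\dG$ be its boundary circle. Bonahon \cite{Bon} embedded the Teichm\"uller space of $S$ in the space of geodesic currents. He also identified the image: it is cut out by a single identity between the masses of boxes of geodesics \cite[Theorem 13]{Bon}.

Now let $G$ be the group of real points of a split simple algebraic group of adjoint type, such as $\PGL(n,\R)$. Denote its simple roots by $\alpha_1,\dots,\alpha_r$, its fundamental weights by $\omega_1,\dots,\omega_r$ and its Jordan projection by $\lambda$. The Cartan matrix $A$ is given by $\alpha_k=\sum_jA_{kj}\omega_j$. Let $\Hit(S,G)$ be the set of conjugacy classes of Hitchin representations $\Gamma\to G$.

Martone and Zhang \cite{MZ} extended the first half of Bonahon's theory. To a positively ratioed representation they attach currents whose intersection numbers with closed curves are the symmetrized fundamental weight lengths. Hitchin representations are positively ratioed, by \cite{MZ} for $\PGL(n,\R)$ and by \cite{BGLPW} in general. If one remembers the orientation of geodesics, as in \cite{Lab2,Rei}, a Hitchin representation $\rho$ therefore has $r$ oriented currents $\mu^\rho_1,\dots,\mu^\rho_r$. Their symmetrizations are the currents of \cite{MZ}.

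The goal of this paper is to prove the second half, that is, to describe the image of $\rho\mapsto(\mu_1^\rho,\dots,\mu_r^\rho)$. The description uses nothing about $G$ except its Cartan matrix.

An \emph{oriented current} is a $\Gamma$-invariant Radon measure on the space $\ddG$ of ordered pairs of distinct points of $\dG$. A \emph{box} is a set $[x_0,x_1]\times[y_0,y_1]$, where $x_0,x_1,y_0,y_1$ are distinct and in positive cyclic order. A current is \emph{regular} if it gives positive mass to every box, and zero mass to the horizontal and vertical segments in every box.

\begin{definition}\label{def:toda}
Let $A$ be a real $r\times r$ matrix. A tuple $(\mu_1,\dots,\mu_r)$ of regular oriented currents \emph{solves the Toda equations} for $A$ if, for each $k$ and each box $[x_0,x_1]\times[y_0,y_1]$, the measure
\[\exp\Big(\sum_{j}A_{kj}\,\mu_j\big([x_0,x]\times[y_0,y]\big)\Big)\,d\mu_k(x,y)\]
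is the product of a measure on $[x_0,x_1]$ and a measure on $[y_0,y_1]$.
\end{definition}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $A$ be an indecomposable generalized Cartan matrix. If $A$ is not of finite type, then its Toda equations have no solution. If $A$ is the Cartan matrix of $G$, then $\rho\mapsto(\mu^\rho_1,\dots,\mu^\rho_r)$ is a bijection from $\Hit(S,G)$ onto the set of solutions.
\end{thm}

When the Weyl group contains $-1$, each $\mu_k^\rho$ is invariant under reversing orientation, so the theorem describes the image of the Martone--Zhang map itself. For $\PGL(n,\R)$, Labourie \cite{Lab2} characterized the cross ratio underlying $\mu_1^\rho$ by the vanishing and non-vanishing of certain determinants. Theorem \ref{thm:main} is of a different nature, and covers all types in the same way.

If the currents had smooth densities, Definition \ref{def:toda} would be the classical two-dimensional Toda system. That system was solved locally by Leznov and Saveliev \cite{LS}, and we use their formula. Two further things are needed here. The formula has to be applied to singular measures, since Hitchin currents are typically singular. Also, it produces two unrelated curves of flags, one for each endpoint of a geodesic, and one has to prove that they coincide and close up.

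Theorem \ref{thm:main} has a dynamical form. A \emph{H\"older length function} is the period function of a H\"older cocycle over $\dG$. It has a cross ratio, and when this cross ratio is positive it defines an oriented current (see Section \ref{sec:entropy}).

\begin{cor}[Section \ref{sec:entropy}]\label{cor:entropy}
Let $\ell_1,\dots,\ell_r$ be H\"older length functions with currents $\mu_1,\dots,\mu_r$, and put $a_k=\sum_jA_{kj}\ell_j$, where $A$ is the Cartan matrix of $G$. The following are equivalent.
\begin{enumerate}
\item There is a Hitchin representation $\rho:\Gamma\to G$ with $\ell_k=\omega_k\circ\lambda\circ\rho$ for all $k$.
\item For all $k$, the function $a_k$ is positive and has entropy $1$, and $\mu_k$ is a positive multiple of its Bowen--Margulis current.
\end{enumerate}
\end{cor}

The new implication is $(2)\Rightarrow(1)$, in which no representation is given in advance. In the other direction, Potrie and Sambarino \cite{PS} proved that the simple roots of a Hitchin representation into $\PGL(n,\R)$ have entropy $1$. Bridgeman, Canary, Labourie and Sambarino \cite{BCLS2} identified $\mu_1^\rho$ with the Bowen--Margulis current of the first root. For $r=1$, the corollary says that a cross ratio whose current has maximal entropy is a multiple of a hyperbolic one. For negatively curved surfaces and smooth contact Anosov flows, this is the entropy rigidity of Katok \cite{Kat} and Foulon \cite{Fou}. For the relation between cross ratios and Gibbs currents in the H\"older category, see \cite{Led,Ham,Tho}.

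The principal application of currents in \cite{MZ} is a systolic inequality: for the length functions that are dual to currents, entropy times systole is bounded in terms of $S$. The simple root lengths are out of reach of that method, because their cross ratios are differences of positive ones. The Toda equations turn out to be a substitute for positivity. Since these lengths have entropy $1$, the systolic inequality takes the following form.

\begin{thm}[Section \ref{sec:systole}]\label{thm:systole}
There is a constant $C_G$, depending only on $G$, with the following property. For every Hitchin representation $\rho:\Gamma\to G$ and every simple root $\alpha_k$, some $\gamma\in\Gamma\setminus\{1\}$ satisfies
\[\alpha_k\big(\lambda(\rho(\gamma))\big)\leq C_G\,|\chi(S)|.\]
For $G=\PGL(n,\R)$ one can take $C_G=11000\,n^3$.
\end{thm}

Thus every Hitchin representation has an element whose $k$-th and $(k+1)$-st eigenvalues have bounded ratio. This holds even along sequences in which the Hilbert systole tends to infinity. We make no attempt to optimize the constant.

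Section \ref{sec:background} sets up the equations and recalls the facts we need about positivity. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, Corollary \ref{cor:entropy} in Section \ref{sec:entropy}, and Theorem \ref{thm:systole} in Section \ref{sec:systole}. Appendix \ref{app} contains an integration by parts that is used in Section \ref{sec:systole}.

\section{Currents and Hitchin representations}\label{sec:background}

In this section we derive the first consequences of the Toda equations, and then define the currents $\mu_k^\rho$. Throughout, $[x,x']$ is the positively oriented arc of $\dG$ from $x$ to $x'$. The attracting and repelling fixed points of $\gamma\in\Gamma\setminus\{1\}$ are $\gamma^+$ and $\gamma^-$.

\subsection{Leaf measures}
Given regular currents $\mu_j$ and a box $[x_0,x_1]\times[y_0,y_1]$, put
\[\varphi_j(x,y)=\mu_j\big([x_0,x]\times[y_0,y]\big).\]
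These functions are continuous. The Toda equations on the box read
\begin{equation}\label{eq:toda}
\exp\Big(\sum_jA_{kj}\varphi_j\Big)\mu_k=p_k\otimes q_k .
\end{equation}
By regularity, the finite measures $p_k$ and $q_k$ have full support and no atoms. They are unique up to replacing $(p_k,q_k)$ by $(cp_k,c^{-1}q_k)$.

\begin{lem}\label{lem:leaf}
Let $(\mu_j)$ solve the Toda equations for a real matrix $A$. For each $k$ and each $x\in\dG$ there is a Radon measure $q_k^x$ on $\dG\setminus\{x\}$, unique up to a positive scalar, whose restriction to $J$ is proportional to the factor $q_k$ of every box $[x,x_1]\times J$. Moreover:
\begin{enumerate}
\item If $[x,x']\times[y_0,y_1]$ is a box, then on $[y_0,y_1]$
\[\frac{dq_k^{x'}}{dq_k^x}(y)=\mathrm{const}\cdot\exp\Big(-\sum_jA_{kj}\,\mu_j\big([x,x']\times[y_0,y]\big)\Big).\]
\item On a box $I\times J$, the conditional measure of $\mu_k$ on $\{x\}\times J$ is proportional to $q_k^x|_J$.
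\item The measure $\gamma_*q_k^x$ is proportional to $q_k^{\gamma x}$. For $\gamma\neq1$ there is a number $s_k(\gamma)>0$ such that $q_k^{\gamma^-}(\gamma E)=e^{-s_k(\gamma)}q_k^{\gamma^-}(E)$ for all Borel sets $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Moving $x_1$ or $y_1$ only restricts (\ref{eq:toda}). Moving $y_0$ changes each $\varphi_j$ by a function of $x$ alone, so it does not change $q_k$ up to scale. The factors $q_k$ therefore patch together over the interval $\dG\setminus\{x\}$.

Moving the left side of the box from $x$ to $x'$ subtracts $\mu_j([x,x']\times[y_0,y])$ from $\varphi_j$. This gives (1), and (2) follows from (1) and (\ref{eq:toda}). The first statement in (3) follows from $\Gamma$-invariance. It gives the scaling formula, and $s_k(\gamma)>0$ because $\gamma$ maps a small arc around $\gamma^+$ into its own interior.
\end{proof}

We call the $q_k^x$ the \emph{leaf measures}. They already give the first part of Theorem \ref{thm:main}.

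\begin{prop}\label{prop:finite}
If the Toda equations for an indecomposable generalized Cartan matrix $A$ have a solution, then $A$ is of finite type.
\end{prop}

\begin{proof}
Take $\gamma\neq1$ and $y\in(\gamma^+,\gamma^-)$. Put $u_j=\mu_j([\gamma^-,\gamma^+]\times[\gamma y,y])>0$. Let $D$ be the continuous density of $q_k^{\gamma^+}$ with respect to $q_k^{\gamma^-}$ on $(\gamma^+,\gamma^-)$. Parts (1) and (3) of Lemma \ref{lem:leaf} give two expressions for $\log D(\gamma y)-\log D(y)$, so that
\[\sum_jA_{kj}u_j=s_k(\gamma)+s_k(\gamma^{-1})>0 .\]
The existence of a positive vector $u$ with $Au$ positive characterizes finite type \cite[Theorem 4.3]{Kac}.
\end{proof}

\subsection{Flags and positivity}
\textbf{From now on, $A$ is the Cartan matrix of $G$.} Fix Chevalley generators $e_k,f_k,h_k$, so that $A_{kj}=\alpha_k(h_j)$. Let $B^\pm$ be the corresponding opposite Borel subgroups, $U^\pm$ their unipotent radicals, and $H=B^+\cap B^-$. Since $G$ is adjoint, $(\alpha_1,\dots,\alpha_r):H\to(\R^*)^r$ is an isomorphism.

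We view $B^\pm$ as points of the flag manifold $\Fl=G/B^+$. The group $G$ acts transitively on transverse pairs of flags, and $H$ is the stabilizer of $(B^-,B^+)$. The flags transverse to $B^-$ are the flags $F\cdot B^+$ with $F\in U^-$. The flags transverse to $B^+$ are the flags $E^{-1}\cdot B^-$ with $E\in U^+$.

Let $V_k$ be the $k$-th fundamental representation of the simply connected form of $G$, which we regard as containing $U^\pm$. Let $v_k$ be a highest weight vector. Let $v_k^*$ be the linear form that equals $1$ on $v_k$ and vanishes on the other weight spaces, and put $\Delta_k(g)=v_k^*(gv_k)$.

A flag fixes one line in $V_k$ and one line in $V_k^*$. For flags $\zeta,\zeta'$, let $\langle\zeta,\zeta'\rangle_k$ be the value of a covector of $\zeta$ on a vector of $\zeta'$. For example, we may take $\langle E^{-1}B^-,FB^+\rangle_k=\Delta_k(EF)$. Two flags are transverse if and only if all $r$ pairings are non-zero, and $\langle\zeta,\zeta\rangle_k=0$. When each $\zeta_i$ is transverse to each $\zeta'_j$, the cross ratio
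\[\CR_k(\zeta_0,\zeta_1;\zeta_0',\zeta_1')=\log\left|\frac{\langle\zeta_0,\zeta_0'\rangle_k\,\langle\zeta_1,\zeta_1'\rangle_k}{\langle\zeta_0,\zeta_1'\rangle_k\,\langle\zeta_1,\zeta_0'\rangle_k}\right|\]
is well defined and $G$-invariant.

Let $\chi_k:U^-\to\R$ be the homomorphism with $\chi_k(\exp tf_j)=\delta_{jk}t$, and define $\chi_k^+:U^+\to\R$ in the same way using the $e_j$. Let $N$ be the length of the longest element $w_0$ of the Weyl group. Let $U^-_{\geq0}$ be the monoid generated by the elements $\exp(tf_k)$ with $t\geq0$. Let $U^-_{>0}$ be the set of products $\exp(t_1f_{k_1})\cdots\exp(t_Nf_{k_N})$, where all $t_i>0$ and $(k_1,\dots,k_N)$ is a reduced word for $w_0$.

We use two results of Lusztig \cite[Sections 2 and 4]{Lus}. First, $U^-_{\geq0}$ is closed. Second, a product of elements $\exp(tf_k)$ with $t>0$ lies in $U^-_{>0}$ whenever its sequence of indices contains a reduced word for $w_0$ as a subsequence.

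\begin{definition}\label{def:positive}
A map $\xi:\dG\to\Fl$ is \emph{positive} if for every $x\in\dG$ there is $g\in G$ such that $g\xi(x)=B^-$ and $g\xi(y)=F(y)B^+$ for $y\neq x$, where $F(y)\in U^-$ and $F(y)^{-1}F(y')\in U^-_{>0}$ whenever $x,y,y'$ are in positive cyclic order.
\end{definition}

The usual definition allows $g$ to depend on a finite set of points $y$. The two definitions agree: $g$ is determined up to $B^-$, and the condition only constrains the signs of its $H$-component.

\subsection{Hitchin representations}
A representation $\Gamma\to G$ is \emph{Hitchin} if, up to conjugation, it can be deformed to a \emph{principal Fuchsian} one. The latter is a discrete faithful representation into $\PSL(2,\R)$ followed by the principal embedding. The next theorem is due to Fock and Goncharov \cite[Theorems 1.14 and 1.15]{FG}, and to Labourie \cite{Lab1} and Guichard \cite{Gui} for $\PGL(n,\R)$. See also \cite{GLW}.

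\begin{thm}\label{thm:FG}
A representation $\rho:\Gamma\to G$ is Hitchin if and only if there is a continuous, $\rho$-equivariant, positive map $\xi:\dG\to\Fl$. In that case $\rho$ is Borel Anosov and $\xi$ is its limit map.
\end{thm}

The currents of $\rho$ are defined by
\begin{equation}\label{eq:current}
\mu_k^\rho\big([x_0,x_1]\times[y_0,y_1]\big)=\CR_k\big(\xi(x_0),\xi(x_1);\xi(y_0),\xi(y_1)\big).
\end{equation}
Proposition \ref{prop:forward} will show in particular that this formula defines a regular current. The current of \cite{MZ} gives a box $I\times J$ the mass $\frac12(\mu_k^\rho(I\times J)+\mu_k^\rho(J\times I))$.

\section{From currents to representations}\label{sec:main}

The purpose of this section is to prove Theorem \ref{thm:main}. We first solve the equations on one box, and then use the action of $\Gamma$ to pass to the whole circle.

\subsection{Horizontal arcs}
Let $\mathcal D$ be the $G$-invariant distribution on $\Fl$ that is spanned at $B^+$ by the images of $f_1,\dots,f_r$. At $B^-$ it is spanned by the images of $e_1,\dots,e_r$. A continuous map from a compact interval to $\Fl$ is \emph{horizontal} if, after a change of parameter by a homeomorphism, it is Lipschitz and almost everywhere tangent to $\mathcal D$.

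Suppose that $X(x)=E(x)^{-1}B^-$ and $Y(y)=F(y)B^+$ are horizontal. Then $\chi_k^+\circ E$ and $\chi_k\circ F$ are continuous functions of bounded variation. Their derivatives $p_k$ and $q_k$ are signed measures without atoms, and
\begin{equation}\label{eq:ode}
dE=\Big(\sum_ke_k\,dp_k\Big)E,\qquad dF=F\Big(\sum_kf_k\,dq_k\Big).
\end{equation}
Conversely, let $p_k,q_k$ be finite signed measures without atoms. Then (\ref{eq:ode}) has a unique solution with given initial values, and this solution defines horizontal arcs. To see this, choose parameters in which the measures have bounded densities.

\begin{lem}\label{lem:positive}
Let $F$ be a continuous map from a compact interval to $U^-$. Then $F(y)^{-1}F(y')\in U^-_{>0}$ for all $y<y'$ if and only if $FB^+$ is horizontal and every function $\chi_k\circ F$ is strictly increasing.
\end{lem}

\begin{proof}
Suppose that the first condition holds. Each $\chi_k\circ F$ is strictly increasing, so we can use $s=\sum_k\chi_k\circ F$ as a parameter. The element $F(s)^{-1}F(s')$ is a product of $N$ factors $\exp(t_if_{k_i})$ with $t_i>0$ and $\sum t_i=s'-s$. In a faithful representation it therefore equals
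\[1+\sum_k\big(\chi_k(F(s'))-\chi_k(F(s))\big)f_k+O\big((s'-s)^2\big).\]
Hence $F$ is Lipschitz in $s$ and satisfies (\ref{eq:ode}).

Suppose now that the second condition holds. By (\ref{eq:ode}), $F(y)^{-1}F(y')$ is a limit of products of elements $\exp(q_k(J)f_k)$, where $J$ runs over the pieces of a fine partition of $[y,y']$. So it lies in $U^-_{\geq0}$.

Cut $[y,y']$ into $N$ subintervals. This writes $F(y)^{-1}F(y')$ as a product of $N$ elements of $U^-_{\geq0}$, on each of which every $\chi_k$ is positive. Each of these elements is a product of generators in which every index occurs with a positive parameter. The concatenation of these $N$ words contains a reduced word for $w_0$, so the product lies in $U^-_{>0}$.
\end{proof}

The next lemma is the formula of Leznov and Saveliev, written for measures. The algebraic identity in its proof is a case of \cite[Theorem 1.17]{FZ}.

\begin{lem}\label{lem:LS}
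Let $E$ and $F$ solve (\ref{eq:ode}) on $[x_0,x_1]$ and $[y_0,y_1]$, with $E(x_0)=F(y_0)=1$. Put $\tau_k(x,y)=\Delta_k(E(x)F(y))$. If all the $\tau_j$ are positive on $[x_0,x_1]\times[y_0,y_1]$, then
\begin{equation}\label{eq:LS}
\log\tau_k(x,y)=\int_{[x_0,x]\times[y_0,y]}\prod_j\tau_j^{-A_{kj}}\;d(p_k\otimes q_k).
\end{equation}
\end{lem}

\begin{proof}
For $g$ in the simply connected group, put
\[D(g)=v_k^*(gv_k)\,v_k^*(e_kgf_kv_k)-v_k^*(e_kgv_k)\,v_k^*(gf_kv_k).\]
An element of $U^+$ fixes $v_k$ and adds a multiple of $v_k$ to $f_kv_k$. So $D$ is right $U^+$-invariant, and similarly it is left $U^-$-invariant. On the torus, $D$ is the character $2\omega_k-\alpha_k$. Hence $D=\Delta_k^2\prod_j\Delta_j^{-A_{kj}}$ on the open Bruhat cell.

Choose parameters in which $E$ and $F$ are Lipschitz, write $p_k',q_k'$ for the densities, and let $g=E(x)F(y)$. For $j\neq k$ we have $v_k^*\circ e_j=0$ and $f_jv_k=0$. So for almost every $x$, and all $y$,
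\[\partial_x\log\tau_k=p_k'(x)\,\frac{v_k^*(e_kgv_k)}{v_k^*(gv_k)}.\]
The right side vanishes at $y=y_0$. It is Lipschitz in $y$, with derivative $p_k'(x)q_k'(y)D(g)/\Delta_k(g)^2$. Since $\tau_k(x_0,\cdot)=1$, integrating twice gives (\ref{eq:LS}).
\end{proof}

Since $\tau_k=1$ on the left and bottom sides of the box, we also have
\begin{equation}\label{eq:tau}
\log\tau_k(x,y)=\CR_k\big(X(x_0),X(x);Y(y_0),Y(y)\big),
\end{equation}
where $X=E^{-1}B^-$ and $Y=FB^+$.

\subsection{The equations on a box}

\begin{definition}
Let $\mu=(\mu_1,\dots,\mu_r)$ be regular currents. A \emph{realization} of $\mu$ on a box $I\times J$ is a pair of horizontal arcs $X:I\to\Fl$ and $Y:J\to\Fl$ such that every $X(x)$ is transverse to every $Y(y)$, and
\[\mu_k\big([x,x']\times[y,y']\big)=\CR_k\big(X(x),X(x');Y(y),Y(y')\big)\]
for every $k$ and every box $[x,x']\times[y,y']\subset I\times J$.
\end{definition}

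A realization restricts to a realization on any smaller box, and $G$ acts on realizations.

\begin{prop}\label{prop:box}
The tuple $\mu$ has a realization on a box if and only if it satisfies (\ref{eq:toda}) on that box. In that case $G$ acts simply transitively on the realizations.
\end{prop}

\begin{proof}
Let $(X,Y)$ be a realization on $[x_0,x_1]\times[y_0,y_1]$. Use $G$ to arrange that $X(x_0)=B^-$ and $Y(y_0)=B^+$. By transversality we can write $X=E^{-1}B^-$ and $Y=FB^+$. The functions $\tau_j$ do not vanish, so they are positive. By (\ref{eq:tau}) we have $\log\tau_j=\varphi_j$. Now (\ref{eq:LS}) is exactly (\ref{eq:toda}), with $p_k,q_k$ the signed measures of (\ref{eq:ode}).

Since $p_k\otimes q_k$ is positive and non-zero, $p_k$ and $q_k$ are both positive or both negative. The remaining freedom in the normalization is an element $h\in H$. It replaces $(p_k,q_k)$ by $(\alpha_k(h)p_k,\alpha_k(h)^{-1}q_k)$. So exactly one normalization makes every $q_k$ a probability measure. In this normalization the $p_k$ and $q_k$ are determined by $\mu$, and hence so are $E$ and $F$. This proves simple transitivity.

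Conversely, suppose that (\ref{eq:toda}) holds. Solve (\ref{eq:ode}) using its factors $p_k,q_k$, with $E(x_0)=F(y_0)=1$. Let $I'$ be the set of $x$ such that all the $\tau_j$ are positive on $[x_0,x]\times[y_0,y_1]$. It is a relatively open interval containing $x_0$.

Fix $x_*\in I'$. On $[x_0,x_*]\times[y_0,y_1]$, both $(\log\tau_k)$ and $(\varphi_k)$ are continuous solutions of
\[\psi_k(x,y)=\int_{[x_0,x]\times[y_0,y]}\exp\Big(-\sum_jA_{kj}\psi_j\Big)\,d(p_k\otimes q_k).\]
Put $\delta(x)=\max_{k,y}|\log\tau_k-\varphi_k|(x,y)$ and $p=\sum_kp_k$. Then $\delta(x)\leq C\int_{x_0}^x\delta\,dp$ for some $C$. Since $p$ has no atoms, Gronwall's inequality gives $\delta=0$.

Thus $\tau_k=e^{\varphi_k}\geq1$ over $I'$. It follows that $I'$ is also closed, so $I'=[x_0,x_1]$. By (\ref{eq:tau}) and the additivity of $\CR_k$, the pair $(E^{-1}B^-,FB^+)$ is a realization.
\end{proof}

\subsection{Hitchin currents solve the equations}

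\begin{prop}\label{prop:forward}
Let $\rho$ be Hitchin with limit map $\xi$. Then (\ref{eq:current}) defines regular currents $\mu_k^\rho$. The pair $(\xi,\xi)$ realizes them on every box, and they solve the Toda equations.
\end{prop}

\begin{proof}
By Lemma \ref{lem:positive}, $\xi$ is horizontal on every compact proper arc. Fix a box $[x_0,x_1]\times[y_0,y_1]$. Normalize as in Definition \ref{def:positive} at the point $x_0$, with $F(y_0)=1$. The measures $q_k$ are then positive, with full support.

Write $\xi(x)=E(x)^{-1}B^-$ for $x\in[x_0,y_0)$. The normalization of Definition \ref{def:positive} at the point $y_0$ differs from the present one by an element of $B^-w_0$. Since $w_0$ exchanges simple roots and negative simple roots, each $\chi_k^+\circ E$ is strictly monotone on $[x_0,y_0)$.

As $x$ tends to $y_0$, we have
\begin{equation}\label{eq:infinite}
\CR_k\big(\xi(x_0),\xi(x);\xi(y_0),\xi(y_1)\big)\longrightarrow+\infty,
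\end{equation}
because the pairing of $\xi(x)$ with $\xi(y_0)$ tends to zero and the other three do not. By (\ref{eq:LS}) and (\ref{eq:tau}), this forces $p_k$ to be positive.

So on each box, (\ref{eq:current}) is given by the measure $\prod_j\tau_j^{-A_{kj}}\,p_k\otimes q_k$. These measures agree on overlaps, and they define a regular current. The pair $(\xi,\xi)$ is a realization by definition, so Proposition \ref{prop:box} gives the Toda equations.
\end{proof}

\subsection{Every solution is Hitchin}
\textbf{For the rest of this section, fix a solution $\mu$ of the Toda equations.} Identify the universal cover of $\dG$ with $\R$, with deck transformation $z\mapsto z+1$. The strip
\[\Sigma=\{(x,y)\in\R^2:x<y<x+1\}\]
is the universal cover of $\ddG$, and its compact rectangles project homeomorphically onto boxes. Let $\widetilde\Gamma$ be the group of all lifts to $\R$ of elements of $\Gamma$. It acts diagonally on $\Sigma$.

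\begin{lem}\label{lem:global}
There are continuous maps $X,Y:\R\to\Fl$ that restrict to a realization of $\mu$ on every rectangle in $\Sigma$. The group $G$ acts simply transitively on such pairs. Consequently, there is a homomorphism $\tilde\rho:\widetilde\Gamma\to G$ for which $X$ and $Y$ are equivariant.
\end{lem}

\begin{proof}
By Proposition \ref{prop:box}, the germs of realizations form a locally constant sheaf on $\Sigma$, and $G$ acts simply transitively on each stalk. Since $\Sigma$ is simply connected, $G$ acts simply transitively on the non-empty set of global sections.

A global section is a pair of maps $\Sigma\to\Fl$, the first locally independent of $y$ and the second locally independent of $x$. The vertical and horizontal slices of $\Sigma$ are intervals, so these maps depend only on $x$ and only on $y$, respectively. On any rectangle, the section agrees with a realization defined on a slightly larger rectangle, since both are determined by one germ.

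Finally, $\mu$ is $\Gamma$-invariant, so $(X\circ\tilde\gamma,Y\circ\tilde\gamma)$ is another such pair for each $\tilde\gamma\in\widetilde\Gamma$. It therefore equals $\tilde\rho(\tilde\gamma)(X,Y)$ for a unique $\tilde\rho(\tilde\gamma)\in G$.
\end{proof}

Fix $x\in\R$ and move $X(x)$ to $B^-$. Then $Y=FB^+$ on $(x,x+1)$. By the proof of Proposition \ref{prop:box}, the derivative of $\chi_k\circ F$ is a non-zero multiple of the leaf measure $q_k^x$. After acting by $H$, we may assume that
\begin{equation}\label{eq:leaf}
d(\chi_k\circ F)=q_k^x\qquad\text{on }(x,x+1),\quad k=1,\dots,r.
\end{equation}

Say that a flag is the \emph{attracting flag} of $g\in G$ if it attracts an open dense subset of $\Fl$ under iteration of $g$. There is at most one such flag. If $h\in H$ and $\alpha_k(h)>1$ for all $k$, then $B^+$ is the attracting flag of $h$ and $B^-$ is the attracting flag of $h^{-1}$.

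\begin{lem}\label{lem:dynamics}
Let $\gamma\neq1$, let $\tilde\gamma$ be the lift of $\gamma$ that has fixed points, and let $(x,y)\in\Sigma$ lie over $(\gamma^-,\gamma^+)$. Then $Y(y)$ is the attracting flag of $\tilde\rho(\tilde\gamma)$, and $X(x)$ is the attracting flag of its inverse. Moreover, $\alpha_k(\lambda(\tilde\rho(\tilde\gamma)))=s_k(\gamma)$.
\end{lem}

\begin{proof}
Normalize as in (\ref{eq:leaf}), with $F(y)=1$. The element $h=\tilde\rho(\tilde\gamma)$ fixes $X(x)=B^-$ and $Y(y)=B^+$, so it lies in $H$. Equivariance gives $F\circ\tilde\gamma=hFh^{-1}$, and hence $\chi_k\circ F\circ\tilde\gamma=\alpha_k(h)^{-1}\chi_k\circ F$. Comparing this with Lemma \ref{lem:leaf}(3), we find $\alpha_k(h)=e^{s_k(\gamma)}>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:finite} and \ref{prop:forward}, it remains to show that $\mu=\mu^\rho$ for a Hitchin representation $\rho$, unique up to conjugation.

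Let $\gamma$, $\tilde\gamma$ and $(x,y)$ be as in Lemma \ref{lem:dynamics}. The point $(y,x+1)$ of $\Sigma$ lies over $(\gamma^+,\gamma^-)$, so the lemma also applies to $\tilde\gamma^{-1}$ at this point. Hence $Y(y)$ and $X(y)$ are both the attracting flag of $\tilde\rho(\tilde\gamma)$. Likewise, $X(x)$ and $Y(x+1)$ are both the attracting flag of its inverse.

Lifts of attracting fixed points are dense in $\R$, and so are lifts of repelling fixed points. By continuity,
\[X(z)=Y(z)=Y(z+1)\qquad\text{for all }z\in\R.\]
Thus $X$ and $Y$ descend to a single continuous map $\xi:\dG\to\Fl$. The image under $\tilde\rho$ of the deck transformation fixes the pair $(X,Y)$, so it is trivial. Therefore $\tilde\rho$ descends to a representation $\rho:\Gamma\to G$ for which $\xi$ is equivariant.

By (\ref{eq:leaf}) and Lemma \ref{lem:positive}, the map $\xi$ is positive. So $\rho$ is Hitchin by Theorem \ref{thm:FG}. Since $(\xi,\xi)$ realizes $\mu$, we have $\mu^\rho=\mu$.

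Suppose that $\rho'$ is Hitchin with limit map $\xi'$, and that $\mu^{\rho'}=\mu$. By Proposition \ref{prop:forward}, the lift of $(\xi',\xi')$ is a pair as in Lemma \ref{lem:global}. So $\xi'=g\xi$ for some $g\in G$, and simple transitivity gives $\rho'=g\rho g^{-1}$.
\end{proof}

We record what Lemma \ref{lem:dynamics} says about the solution $\mu^\rho$:
\begin{equation}\label{eq:root}
s_k(\gamma)=\alpha_k\big(\lambda(\rho(\gamma))\big).
\end{equation}

\section{Entropy rigidity}\label{sec:entropy}

Here we translate Theorem \ref{thm:main} into the language of length functions.

\subsection{H\"older length functions}
Consider triples $(\sigma,\bar\sigma,\beta)$ of the following kind. The maps $\sigma,\bar\sigma:\Gamma\times\dG\to\R$ are H\"older cocycles, so that $\sigma(\gamma\eta,y)=\sigma(\gamma,\eta y)+\sigma(\eta,y)$. The function $\beta:\ddG\to\R$ is continuous and satisfies
\begin{equation}\label{eq:beta}
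\beta(\gamma x,\gamma y)=\beta(x,y)-\bar\sigma(\gamma,x)-\sigma(\gamma,y).
\end{equation}
The \emph{H\"older length function} of the triple is $\ell(\gamma)=\sigma(\gamma,\gamma^+)=-\bar\sigma(\gamma,\gamma^-)$. We say that $\ell$ \emph{has current} $\mu$ if, for every box,
\[\mu\big([x_0,x_1]\times[y_0,y_1]\big)=\beta(x_0,y_0)+\beta(x_1,y_1)-\beta(x_0,y_1)-\beta(x_1,y_0).\]
The right side depends only on $\ell$, by \cite{Led}. Linear combinations of triples are triples. The \emph{entropy} of a positive $\ell$ is
\[h(\ell)=\limsup_{t\to\infty}\frac1t\log\#\{[\gamma]\neq1:\ell(\gamma)\leq t\}.\]

For a Hitchin representation $\rho$, put $\ell_k^\rho=\omega_k\circ\lambda\circ\rho$ and $a_k^\rho=\alpha_k\circ\lambda\circ\rho$. Then $\ell_k^\rho$ is a H\"older length function with current $\mu_k^\rho$. To see this, fix a Euclidean norm on $V_k$ and take $\beta(x,y)=\log|\langle\xi(x),\xi(y)\rangle_k|$, computed with unit vectors. The cocycles $\sigma$ and $\bar\sigma$ are the logarithmic norm cocycles of the actions on $V_k$ and $V_k^*$, normalized to have determinant $\pm1$.

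We use the following theorem of Ledrappier \cite{Led}, in the form given by Sambarino \cite[Section 3]{Sam}.

\begin{thm}\label{thm:Led}
Let $\ell$ be a positive H\"older length function. Then $h(\ell)=1$ if and only if there is a probability measure $\nu$ on $\dG$ with
\[\nu(\gamma E)=\int_Ee^{-\sigma(\gamma,y)}\,d\nu(y)\]
for all $\gamma$ and all Borel sets $E$. In that case $\nu$ is unique, there is a unique such measure $\bar\nu$ for $\bar\sigma$, and $e^{-\beta}\,\bar\nu\otimes\nu$ is the Bowen--Margulis current of $\ell$. In other words, this current induces the measure of maximal entropy for the reparametrization of the geodesic flow with periods $\ell$.
\end{thm}

\subsection{Proof of Corollary \ref{cor:entropy}}
Fix $k$, and let $(\sigma,\bar\sigma,\beta)$ be the triple of $a_k=\sum_jA_{kj}\ell_j$. On a box, the exponent $\sum_jA_{kj}\varphi_j$ differs from $\beta$ by a function of $x$ plus a function of $y$. So (\ref{eq:toda}) says that $e^\beta\mu_k$ is a product measure on that box.

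$(2)\Rightarrow(1)$. By Theorem \ref{thm:Led}, $\mu_k$ is a multiple of $e^{-\beta}\bar\nu\otimes\nu$. It gives zero mass to horizontal and vertical segments, because the function $\beta$ of $\ell_k$ is continuous. It has full support, because $\Gamma$ acts minimally on $\dG$. So $(\mu_k)$ solves the Toda equations, and by Theorem \ref{thm:main} it equals $(\mu_k^\rho)$ for a Hitchin representation $\rho$.

The leaf measures are $q_k^x=e^{-\beta(x,\cdot)}\nu$. By (\ref{eq:beta}), this gives $s_k(\gamma)=-\bar\sigma(\gamma,\gamma^-)=a_k(\gamma)$. So $a_k=a_k^\rho$ by (\ref{eq:root}). Since $A$ is invertible, $\ell_k=\ell_k^\rho$ for all $k$.

$(1)\Rightarrow(2)$. The function $a_k$ is positive by (\ref{eq:root}). Put $\nu^x=e^{\beta(x,\cdot)}q_k^x$. By Lemma \ref{lem:leaf}(1), the restriction of $\nu^x$ to a compact arc $J$ is independent of $x\notin J$, up to scale. These restrictions patch to a Radon measure $\tilde\nu$ on $\R$, unique up to scale. By (\ref{eq:beta}) and Lemma \ref{lem:leaf}(3), there is a homomorphism $\kappa:\widetilde\Gamma\to\R_{>0}$ with
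\[\tilde\nu(\tilde\gamma E)=\kappa(\tilde\gamma)\int_Ee^{-\sigma(\gamma,y)}\,d\tilde\nu(y).\]

We claim that $\kappa$ is trivial. If $\tilde\gamma$ has fixed points, compute on the leaf $x=\gamma^-$. This gives $\kappa(\tilde\gamma)=e^{a_k(\gamma)-s_k(\gamma)}$, which equals $1$ by (\ref{eq:root}). The $\chi(S)$-th power of the deck transformation is a product of commutators in $\widetilde\Gamma$, so $\kappa$ also equals $1$ on the deck transformation. These elements generate $\widetilde\Gamma$, which proves the claim.

So $\tilde\nu$ descends to a measure on $\dG$ that, once normalized, is a measure $\nu$ as in Theorem \ref{thm:Led}. Hence $h(a_k)=1$. On each box, $e^\beta\mu_k$ is a product with second factor $\nu$. The first factors patch to a finite measure $p$ on $\dG$ with $\mu_k=e^{-\beta}p\otimes\nu$. The $\Gamma$-invariance of $\mu_k$ shows that $p$ transforms by $e^{-\bar\sigma}$. Thus $p$ is a multiple of $\bar\nu$. \qed

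\section{A systolic inequality for simple roots}\label{sec:systole}

In this section we prove Theorem \ref{thm:systole}. The current $\mu_k^\rho$ gives an invariant measure for the flow with periods $a_k^\rho$, and we first bound its total mass independently of $\rho$. We then use the Toda equations to find an embedded flow box of definite mass and bounded distortion. Recurrence of this box produces a short closed orbit.

\subsection{The total mass}
\textbf{Fix a hyperbolic metric on $S$.} Write $T^1\widetilde S=\ddG\times\R$, with coordinates $(x,y,t)$ in which the geodesic flow is generated by $Z=\partial_t$. Choose a smooth compactly supported function $\theta$ on $T^1\widetilde S$ with $\sum_\gamma\theta\circ\gamma=1$.

Given a triple $(\sigma,\bar\sigma,\beta)$ with length function $\ell$, put $T(z)=-\sum_\gamma\theta(\gamma z)\sigma(\gamma,y)$ for $z=(x,y,t)$. The cocycle identity gives
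\begin{equation}\label{eq:T}
T(\gamma z)=T(z)+\sigma(\gamma,y).
\end{equation}
So $f=ZT$ is a H\"older function on $T^1S$ whose integral over the closed orbit of $\gamma$ is $\ell(\gamma)$. For an oriented current $\mu$, define
\[\langle\ell,\mu\rangle=\int_{T^1S}f\;d(\mu\otimes dt).\]
By Liv\v sic's theorem, any H\"older function with the same periods as $f$ gives the same value.

\begin{lem}\label{lem:symmetry}
If $\ell$ and $\ell'$ have currents $\mu$ and $\mu'$, then $\langle\ell,\mu'\rangle=\langle\ell',\mu\rangle$.
\end{lem}

For symmetric length functions, this is the symmetry of Bonahon's intersection form. In general it is the symmetry of a linking number (compare \cite{Mar}). We prove it in Appendix \ref{app}.

Let $d_k\in\{1,2,3\}$ be the squared length of a long root divided by the squared length of $\alpha_k$. Then the matrix $(d_kA_{kj})$ is symmetric. Define $r_j>0$ by the equations $\sum_jA_{kj}r_j=1$, and put $M_k(\rho)=\langle a_k^\rho,\mu_k^\rho\rangle$. This number is positive, since $\rho$ is Anosov.

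\begin{lem}\label{lem:mass}
For every Hitchin representation $\rho$ and every $k$,
\[M_k(\rho)\leq4\pi^2|\chi(S)|\sum_jd_jr_j.\]
\end{lem}

\begin{proof}
For Hitchin representations $\rho,\rho'$, put
\[Q(\rho,\rho')=\sum_kd_k\langle a_k^\rho,\mu_k^{\rho'}\rangle=\sum_{k,j}d_kA_{kj}\langle\ell_j^\rho,\mu_k^{\rho'}\rangle.\]
This is symmetric in $\rho$ and $\rho'$, by Lemma \ref{lem:symmetry}. By Corollary \ref{cor:entropy} and the variational principle, the entropy of the measure $\mu_k^{\rho'}\otimes dt$ is at most $\langle a_k^\rho,\mu_k^{\rho'}\rangle$, with equality for $\rho=\rho'$. So $Q(\cdot,\rho')$ attains its minimum at $\rho'$.

Let $\rho_s$ be an analytic path of Hitchin representations. By \cite[Proposition 6.2]{BCLS1}, the functions $\ell_j^{\rho_s}$ are the periods of H\"older functions that locally depend analytically on $s$. The masses of the measures $\mu_k^{\rho_s}\otimes dt$ are locally bounded, because limit maps vary continuously. Hence, locally uniformly,
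\[Q(\rho_{s'},\rho_s)-Q(\rho_s,\rho_s)=O(|s-s'|^2).\]
Exchanging $s$ and $s'$ and using the symmetry of $Q$, we see that $Q(\rho_s,\rho_s)$ has derivative zero. So $Q(\rho,\rho)=\sum_kd_kM_k(\rho)$ takes the same value as at a principal Fuchsian representation.

At such a representation, $a_k^\rho$ is the hyperbolic length and $\mu_k^\rho=2r_k\,dx\,dy/(x-y)^2$. The measure $dx\,dy\,dt/(x-y)^2$ has total mass $2\pi^2|\chi(S)|$ on $T^1S$. So $Q(\rho,\rho)=4\pi^2|\chi(S)|\sum_jd_jr_j$, and the lemma follows.
\end{proof}

\textbf{For the rest of this section, fix $\rho$ and $k$, and write $\mu_j=\mu_j^\rho$, $q^x=q_k^x$ and $M=M_k(\rho)$.} Let $\mathcal N$ be the space of triples $(x,y,q)$, where $(x,y)\in\ddG$ and $q$ is a positive multiple of $q^x$. The group $\Gamma$ acts on $\mathcal N$ by $\gamma(x,y,q)=(\gamma x,\gamma y,\gamma_*q)$. This action commutes with the flow $\psi_s(x,y,q)=(x,y,e^sq)$, and both preserve the measure $\mu_k\otimes ds$.

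\begin{lem}\label{lem:N}
The quotient $\Gamma\backslash\mathcal N$ has total mass $M$.
\end{lem}

\begin{proof}
Let $(\sigma,\bar\sigma,\beta)$ be the triple of $a_k^\rho$. By Section \ref{sec:entropy} we may take $q^x=e^{-\beta(x,\cdot)}\nu$. Define a coordinate $s$ on $\mathcal N$ by $q=e^{s+\beta(x,y)}q^x$. By (\ref{eq:beta}), the action of $\Gamma$ becomes
\[\gamma(x,y,s)=(\gamma x,\gamma y,s+\sigma(\gamma,y)).\]

Since $\rho$ is Anosov, $a_k^\rho$ is bounded below by a positive multiple of the hyperbolic length. So after replacing $T$ by its average over a long time interval, we may assume that $f=ZT>0$. The map $(x,y,t)\mapsto(x,y,T(x,y,t))$ is then a homeomorphism from $T^1\widetilde S$ to $\mathcal N$. It is equivariant by (\ref{eq:T}), and it carries $f\,\mu_k\otimes dt$ to $\mu_k\otimes ds$.
\end{proof}

\subsection{A box of bounded distortion}
Choose an ideal triangle $\Omega\subset\widetilde S$ whose $\Gamma$-translates have disjoint interiors, for instance a lift of half of a pair of pants. Let $z_0,z_1,z_2$ be its vertices, in positive order. Put $K=[z_1,z_0]$ and $K'=[z_1,z_2]\subset K$. For $x\in(z_0,z_1)$, let $P^x$ be the probability measure on $K$ that is proportional to $q^x$.

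\begin{lem}\label{lem:goodbox}
There are arcs $I=[x_0,x_1]\subset(z_0,z_1)$ and $J\subset J^+\subset K'$ with the following properties, where $P=P^{x_0}$.
\begin{enumerate}
\item The arc $J$ and each of the two components of $J^+\setminus J$ have $P$-measure $\frac18$.
\item For all $x\in I$, we have $\frac12\leq dP^x/dP\leq2$ on $J^+$, and $P^x(K')<\frac23$.
\item $\mu_k(I\times J)\geq\frac1{320}$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $x\mapsto P^x(K')$ is continuous. We claim that it tends to $1$ as $x\to z_1$, and to $0$ as $x\to z_0$.

The ratio $q^x([y_2,y_3])/q^x([y_1,y_2])$ is a continuous $\Gamma$-invariant function of $(x,y_1,y_2,y_3)$, and it vanishes when $y_3=y_2$. As $x\to z_1$, use elements of $\Gamma$ to move the triple $(x,z_1,z_2)$ into a fixed compact set of distinct triples. The distance between the images of $z_2$ and $z_0$ then tends to zero, by invariance of the classical cross ratio. So $P^x([z_2,z_0])/P^x(K')\to0$. The other limit is proved in the same way.

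Let $x_0$ be the last point at which $P^x(K')=\frac12$, so that $P^x(K')\geq\frac12$ for all $x\in[x_0,z_1)$. By (\ref{eq:infinite}), we can choose $x_1$ with $\mu_k([x_0,x_1]\times K)=\frac1{20}$. Choose $y_i\in K'$ with $P([z_1,y_i])=\frac i8$ for $i=1,2,3$. Put $J^+=[y_1,z_2]$ and $J=[y_2,y_3]$. Then (1) holds.

Fix $x\in I$. By Lemma \ref{lem:leaf}(1), $dP^x/dP$ is proportional to $e^{\Psi-\Phi}$, where
\begin{align*}
\Phi(y)&=2\mu_k\big([x_0,x]\times[z_1,y]\big)+\mathrm{const},\\
\Psi(y)&=\sum_{j\neq k}|A_{kj}|\,\mu_j\big([x_0,x]\times[z_1,y]\big)+\mathrm{const}.
\end{align*}
Choose the constants so that $\Phi(z_2)=\Psi(z_2)=0$. Both functions are non-decreasing on $K$, and $\Phi(z_0)-\Phi(z_1)\leq\frac1{10}$.

Let $E_-$ and $E_+$ be the integrals of $e^{\Psi-\Phi}\,dP$ over $K'$ and over $K\setminus K'$. The inequality $P^x(K')\geq\frac12$ says that $E_+\leq E_-$. Therefore
\begin{equation}\label{eq:chain}
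\tfrac12e^{-\Phi(z_0)}\leq E_+\leq E_-\leq e^{-\Phi(z_1)}\int_{K'}e^\Psi\,dP\leq\tfrac12e^{-\Phi(z_1)}.
\end{equation}
In particular $E_-/E_+\leq e^{1/10}$, so $P^x(K')<\frac23$. Also $e^{-1/10}\leq E_-+E_+\leq e^{1/10}$.

Now let $y\in J^+$. Since $\Psi$ is non-decreasing and $\Psi\leq0$ on $K'$, the inequalities (\ref{eq:chain}) give
\[e^{-1/10}\leq2\int_{K'}e^\Psi\,dP\leq\tfrac14e^{\Psi(y)}+\tfrac34.\]
So $e^{\Psi(y)}\geq4e^{-1/10}-3>0.6$. Hence $0.6\leq e^{\Psi-\Phi}\leq e^{1/10}$ on $J^+$. Dividing by $E_-+E_+$ gives (2).

Finally, (1) and (2) give $P^x(J)\geq\frac1{16}$ for all $x\in I$. By Lemma \ref{lem:leaf}(2), $\mu_k(I\times J)\geq\frac1{16}\cdot\frac1{20}$, which is (3).
\end{proof}

\begin{lem}\label{lem:embedded}
The set
\[\mathcal B=\big\{(x,y,q)\in\mathcal N:x\in I,\ y\in J,\ 1<q(K)\leq\tfrac32\big\}\]
has mass greater than $\frac1{800}$, and $\gamma\mathcal B\cap\mathcal B=\emptyset$ for all $\gamma\neq1$.
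\end{lem}

\begin{proof}
The mass of $\mathcal B$ is at least $\frac1{320}\log\frac32>\frac1{800}$.

Suppose that $(x,y,q)\in\mathcal B\cap\gamma\mathcal B$ with $\gamma\neq1$. The geodesic from $x$ to $y$ crosses both $\Omega$ and $\gamma\Omega$, and these triangles have disjoint interiors. By symmetry we may assume that it crosses $\Omega$ first.

It leaves $\Omega$ through the side with endpoints $z_1$ and $z_2$. So the vertices of $\gamma\Omega$ lie in $K'$, and $\gamma K\subset K'$. By Lemma \ref{lem:goodbox}(2),
\[q(\gamma K)\leq q(K')=P^x(K')\,q(K)<1.\]
On the other hand, $(x,y,q)\in\gamma\mathcal B$ requires $q(\gamma K)>1$. This is a contradiction.
\end{proof}

\subsection{Closing up}

\begin{proof}[Proof of Theorem \ref{thm:systole}]
For integers $0\leq i\leq800M$, consider the images of the sets $\psi_{4i}(\mathcal B)$ in $\Gamma\backslash\mathcal N$. By Lemmas \ref{lem:N} and \ref{lem:embedded}, they cannot be pairwise disjoint. So there are $s\in[4,3200M]$, $\gamma\in\Gamma$, and points $(x,y,q)$ and $(x',y',q')$ of $\mathcal B$ such that
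\[\psi_s(x,y,q)=\gamma(x',y',q').\]
This means that $x=\gamma x'$, that $y=\gamma y'$, and that $q(\gamma E)=e^{-s}q'(E)$ for all Borel sets $E\subset\dG\setminus\{x'\}$.

The arc $\gamma J^+$ contains the point $y\in J$, does not contain $x$, and has $q$-measure at most $\frac32e^{-4}<\frac1{16}$. By Lemma \ref{lem:goodbox}, each component of $J^+\setminus J$ has $q$-measure at least $\frac1{16}$. So $\gamma J^+$ lies in the interior of $J^+$. It follows that $\gamma\neq1$ and $\gamma^-\notin J^+$.

For a Borel set $E\subset J^+$, Lemma \ref{lem:goodbox}(2) gives
\[P(\gamma E)\geq\tfrac12P^x(\gamma E)\geq\tfrac13q(\gamma E)=\tfrac13e^{-s}q'(E)\geq\tfrac16e^{-s}P(E).\]
Thus $P(\gamma^mJ^+)\geq(e^{-s}/6)^mP(J^+)$ for all $m\geq0$.

By Lemma \ref{lem:leaf}(1), the measures $P$ and $q^{\gamma^-}$ are comparable on $J^+$. By Lemma \ref{lem:leaf}(3) and (\ref{eq:root}), we have $q^{\gamma^-}(\gamma^mJ^+)=e^{-ma_k^\rho(\gamma)}q^{\gamma^-}(J^+)$. Letting $m\to\infty$ and using Lemma \ref{lem:mass}, we obtain
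\[a_k^\rho(\gamma)\leq s+\log6\leq12800\,\pi^2|\chi(S)|\sum_jd_jr_j+2.\]

For $G=\PGL(n,\R)$ we have $d_j=1$ and $r_j=j(n-j)/2$. So $\sum_jd_jr_j=(n^3-n)/12$, and the right side is less than $11000\,n^3|\chi(S)|$.
\end{proof}

\appendix

\section{Symmetry of the pairing}\label{app}

This appendix contains the proof of Lemma \ref{lem:symmetry}. The idea is to write both sides as the integral of $\eta\wedge d\eta'$ for suitable $1$-forms $\eta$ and $\eta'$ of low regularity.

Given a triple $(\sigma,\bar\sigma,\beta)$ with current $\mu$, define a distributional $1$-form on $T^1\widetilde S$ by
\[\eta=dT+(\partial_y\beta)\,dy.\]
The group $\Gamma$ acts smoothly in the coordinates $(x,y,t)$. By (\ref{eq:beta}) and (\ref{eq:T}), $\eta$ is $\Gamma$-invariant, so it descends to $T^1S$. We have $\eta(Z)=f$ and $d\eta=\partial_x\partial_y\beta\;dx\wedge dy$, and the coefficient $\partial_x\partial_y\beta$ is the measure $\mu$. Orient $T^1S$ by $dt\wedge dx\wedge dy$. Then for every smooth $1$-form $\vartheta$,
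\begin{equation}\label{eq:pair}
\int_{T^1S}\vartheta\wedge d\eta=\int_{T^1S}\vartheta(Z)\;d(\mu\otimes dt).
\end{equation}

Write $T^1S=\Gamma\backslash\PSL(2,\R)$, and let $R_g$ denote right translation by $g$. Choose smooth probability densities $\phi_\epsilon$ on $\PSL(2,\R)$ that are invariant under inversion, are supported within distance $\epsilon$ of the identity, and satisfy $\|d\phi_\epsilon\|_{L^1}=O(1/\epsilon)$. Then
\[\eta_\epsilon=\int R_g^*\eta\;\phi_\epsilon(g)\,dg\]
is a smooth $1$-form.

We claim that $\eta_\epsilon(Z)\to f$ uniformly as $\epsilon\to0$. Let $W_1,W_2,W_3$ be a basis of left-invariant vector fields. Write $(R_g)_*Z=Z+\sum_ic_i(g)W_i$, where the $c_i$ are smooth and $c_i(1)=0$. Then
\[\eta_\epsilon(Z)(z)=\int f(zg)\phi_\epsilon(g)\,dg+\sum_i\int\eta(W_i)(zg)\,c_i(g)\phi_\epsilon(g)\,dg,\]
where the last integrals are understood in the sense of distributions. The first term converges uniformly to $f$.

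Locally, $\eta(W_i)=W_iT+(W_iy)\,\partial_y\beta$. This is a sum of two terms of the form $Wu$, with $W$ a smooth vector field and $u$ a continuous function. Replace $u$ by $u-u(z)$ and integrate by parts. The function $c_i\phi_\epsilon$ and its first derivatives are bounded in $L^1$, uniformly in $\epsilon$. So each such term is at most a constant times the oscillation of $u$ on the $\epsilon$-ball around $z$. This tends to zero uniformly on a compact fundamental domain, which proves the claim.

Now let $\eta'$ be the form associated to $\ell'$. The smoothing operator commutes with $d$, and it is self-adjoint for the wedge pairing because $\phi_\epsilon$ is invariant under inversion. Together with Stokes' theorem, this gives
\[\int\eta_\epsilon\wedge d\eta'=\int\eta\wedge d\eta'_\epsilon=\int\eta'_\epsilon\wedge d\eta.\]
By (\ref{eq:pair}) and the claim, the left side converges to $\langle\ell,\mu'\rangle$ and the right side converges to $\langle\ell',\mu\rangle$. \qed

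\end{document}
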